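# Weight one forms on the Drinfeld tower and supersingular representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $K=\mathbb Q_p$, Junger matched the positive equivariant line bundles of weight $-1$ on the special fibre of the Drinfeld half-plane with supersingular representations. We show that these bundles characterise supersingularity over every $p$-adic field $K$. We then lift the construction to characteristic zero on the whole Drinfeld tower. For every $K$, it attaches nonzero, pairwise non-isomorphic Banach representations of $\mathrm{GL}_2(K)$ to the irreducible smooth representations of dimension $>1$ of the quaternion group $D^\times/\varpi^{\mathbb Z}$. They are admissible exactly when $K=\mathbb Q_p$, and in that case they realise the $p$-adic Langlands correspondence in Hodge–Tate weights $(0,0)$.

## Introduction

Let $p$ be a prime, $K$ a finite extension of $\mathbb Q_p$ with residue field $\mathbb F=\mathbb F_q$, and $G=\mathrm{GL}_2(K)$. We study the representations of $G$ carried by integral forms of weight one on the Drinfeld half-plane $\mathbb H$ and its coverings. Integral structures on the semistable model $\hat{\mathbb H}$ were considered by Teitelbaum [Tei93] and Grosse-Klönne [GK04]. Pan [Pan17] treated weight two on the first covering.

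Junger [Jun23] classified the line bundles on $\hat{\mathbb H}$, and on its special fibre $\bar{\mathbb H}$, which are equivariant under the subgroup $[G]_2$ of matrices whose determinant has even valuation. Linden [Lin25] has since treated the generic fibre. Such a bundle $\mathcal L$ has degrees $k_0,k_1$ on the two orbits of components of $\bar{\mathbb H}$. It is *positive of weight $-1$* if $k_0,k_1\ge0$ and $k_0+k_1=q-1$. Its sections are then forms of weight one in the usual sense. Put
$$\pi(\mathcal L)=H^0(\bar{\mathbb H},\mathcal L)^\vee .$$

For $K=\mathbb Q_p$ and $p\ne2$, the map $\mathcal L\mapsto\pi(\mathcal L)$ is a bijection from these bundles to the supersingular representations of $[G]_2$ [Jun23, Théorème 6]. For $K$ totally ramified, Junger shows that every supersingular representation is a quotient of some $\pi(\mathcal L)$. Our first result removes all hypotheses on $K$ and $p$.

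**Theorem 1.** *Let $\mathcal L,\mathcal L'$ run through the positive bundles of weight $-1$ on $\bar{\mathbb H}$.*

1. *An irreducible admissible representation of $[G]_2$ is supersingular if and only if it is a quotient of some $\pi(\mathcal L)$.*
2. *$\mathrm{Hom}_{[G]_2}(\pi(\mathcal L),\pi(\mathcal L'))$ is a line if $\mathcal L\cong\mathcal L'$, and is zero otherwise.*
3. *$\pi(\mathcal L)$ is irreducible if $K=\mathbb Q_p$, and has infinite length otherwise.*

When $q\ne p$, the sections on a component no longer form a Serre weight in general. We get around this by starting from a Serre weight of smallest degree.

We turn to characteristic zero. Let $D$ be the quaternion division algebra over $K$, let $\varpi$ be a uniformiser of $K$, and let $\rho$ be an absolutely irreducible smooth representation of $D^\times/\varpi^{\mathbb Z}$. Write $\omega[\rho]$ for the $\rho$-part of the weight one forms on the Drinfeld tower. Let $B(\rho)$ be the Banach representation dual to the bounded forms (§1.2). The sections of Junger's bundles on $\hat{\mathbb H}$ correspond to $\rho$ of level zero.

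**Theorem 2.** *Let $K$ and $p$ be arbitrary. If $\dim\rho=1$, then $B(\rho)=0$. If $\rho$ and $\rho'$ have dimension $>1$, then:*

1. *The bounded forms are dense in $\omega[\rho]$. Equivalently, the dual of $\omega[\rho]$ embeds in $B(\rho)$.*
2. *$\mathrm{Hom}_G(B(\rho),B(\rho'))=\mathrm{Hom}_{D^\times}(\rho,\rho')$.*
3. *$B(\rho)$ is admissible if and only if $K=\mathbb Q_p$.*
4. *$B(\rho)$ has a nonzero continuous $G$-map to an admissible unitary Banach representation.*

Weight one is the borderline case: the Euler characteristic on compact quotients of $\mathbb H$ is zero, so Riemann–Roch produces no sections. We use instead the fact that two weight one forms pair to a differential form on $\mathbb H$ itself. This gives a uniqueness theorem at the boundary and a uniform estimate for a residue complex, without any explicit model of the coverings.

Junger [Jun23, Remarque 0.1] expected that for $K=\mathbb Q_p$ his Banach representations correspond to the Galois representations of Hodge–Tate weights $(0,0)$. Let $V_\rho$ be the Galois representation whose restriction to the Weil group is the Langlands parameter of $\rho$. Let $V\mapsto\Pi(V)$ be the $p$-adic Langlands correspondence. The normalisations are given in §5.

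**Theorem 3.** *If $K=\mathbb Q_p$ and $\dim\rho>1$, then $B(\rho)\cong\Pi(V_\rho)$. Up to unramified twist, the $V_\rho$ are exactly the absolutely irreducible two-dimensional Hodge–Tate representations of weights $(0,0)$.*

**Corollary 4.** *Let $K=\mathbb Q_p$ and $p\neq2$. The map*
$$\mathcal L\longmapsto \mathrm{ind}_{[G]_2}^G\,H^0(\hat{\mathbb H},\mathcal L)^\vee[1/p]$$
*is a bijection from the positive bundles of weight $-1$ on $\hat{\mathbb H}$, modulo $G/[G]_2$, to the $\Pi(V)$ with $V$ a twist of a tamely ramified absolutely irreducible two-dimensional representation.*

So Junger's expectation holds with one correction. Line bundles on $\hat{\mathbb H}$ give only the tame representations and their twists, and the others appear higher in the tower.

**Remark.**

- Theorem 3 is a short deduction from deep results of Colmez, Dospinescu–Le Bras and Colmez–Dospinescu. Its locally analytic part is due to them, and the passage to bounded vectors follows [CDN20]. Theorems 1 and 2 do not use these results, except for admissibility when $K=\mathbb Q_p$.
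- For $K\neq\mathbb Q_p$ we do not decide whether $B(\rho)$ is topologically irreducible.

### Notation

Let $P\subset G$ be the upper triangular subgroup, and put $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\right)$. In the Bruhat–Tits tree, let $s_1=[\mathcal O_K^2]$, $s_0=ws_1$ and $a_0=\{s_0,s_1\}$. Write $G_i$ for the stabiliser of $s_i$, $J=G_0\cap G_1$, and $I_1$ for the pro-$p$ Iwahori subgroup. All group actions are continuous.

In characteristic zero the coefficient field is a finite extension $E/K$ containing a fixed $\varpi^{1/2}$. It has ring of integers $\mathcal O_E$, uniformiser $\varpi_E$ and residue field $k_E$. We enlarge $E$ freely. The continuous dual of a topological $E$-vector space $X$ is $X'$. When $K=\mathbb Q_p$ we take $\varpi=p$.

## 1. Conventions on the Drinfeld tower

### 1.1. The bundles $\mathcal V_\rho$

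Let $\Sigma_n$ be the $n$-th Drinfeld covering modulo $\varpi^{\mathbb Z}$, viewed over $E$. It is a $G$-equivariant Galois covering of $\mathbb H$ whose group is a finite quotient of $D^\times/\varpi^{\mathbb Z}$. We use the following standard facts ([DLB17, §1], [CDN20, §0.1]).

- The action of $u(b)$ on functions has derivative $-d/dz$ at $b=0$.
- The group $G$ permutes the geometric components transitively, through the determinant.
- The stabiliser of a component in the Galois group is the image of $D^1=\ker\mathrm{Nrd}$.

We assume that the components are defined over $E$.

For large $n$, let $\mathcal V_\rho$ be the vector bundle on $\mathbb H$ of $D^\times$-equivariant $\rho^\vee$-valued functions on $\Sigma_n$. It has the connection $d/dz$. A $D^\times$-stable lattice in $\rho^\vee$ gives a pointwise norm $|f|(z)$.

**Lemma 1.1.**

1. *The only $P$-stable subbundles of $\mathcal V_\rho$ are $0$ and $\mathcal V_\rho$. The $P$-equivariant bundle maps $\mathcal V_{\rho'}\to\mathcal V_\rho$ are given by $\mathrm{Hom}_{D^\times}(\rho,\rho')$.*
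2. *If $\dim\rho>1$, then $\mathcal V_\rho$ has no nonzero horizontal global section.*
3. *There is a perfect $\mathrm{SL}_2(K)$-equivariant pairing $\mathcal V_\rho\times\mathcal V_\rho\to\mathcal O_{\mathbb H}$ with $|\langle f,g\rangle|\le|f||g|$.*

*Proof.* A $P$-stable subbundle is stable under $d/dz$. Its pullback to $\Sigma_n$ is therefore a constant subspace of $\rho^\vee$ on each component. Since $P$ is transitive on components, this subspace is the same everywhere, and so it is $D^\times$-stable. The same argument applies to maps.

A horizontal section takes its values in $(\rho^\vee)^{D^1}$, which is zero if $\dim\rho>1$.

Every $d\in D^1$ is conjugate in $D^\times$ to $\bar d=d^{-1}$. Hence $\rho|_{D^1}$ is self-dual. Apply a nondegenerate $D^1$-invariant form on one fixed component, and rescale. ∎

### 1.2. Bounded forms

Let $\mathcal E_\rho$ be $\mathcal V_\rho$ with the action
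$$g*f=\det(g)\,\varpi^{-v(\det g)/2}\,(a-cz)^{-1}\,g\cdot f,\qquad g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right).\tag{1}$$
Put $\omega[\rho]=H^0(\mathbb H,\mathcal E_\rho)$, a reflexive Fréchet space. Let $y(z)=\min_{x\in K}|z-x|$. The metric $|f|\,y^{1/2}$ on $\mathcal E_\rho$ is $G$-invariant, and we write $\|f\|_X$ for its supremum on $X$. A form is *bounded* if $\|f\|_{\mathbb H}<\infty$.

We use three kinds of preimages under the reduction map to the tree:

- $\mathbb H_s$, the preimage of a vertex $s$;
- $C_a$, the preimage of the midpoint of an edge $a$, which is a circle;
- $X_s$, the preimage of the closed ball of radius $1/2$ around $s$.

For a finite ball $F$ of vertices, put $X_F=\bigcup_{s\in F}X_s$.

By the maximum principle, the supremum of $|f|$ on $X_s$ is attained on the circles $C_a$. Its supremum above an edge is attained above the endpoints. On these sets $y$ varies by a bounded factor. The bounded forms are therefore $M_\rho[1/p]$, where
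$$M_\rho=\{f\in\omega[\rho]:\ \|f\|_{\mathbb H_s}\le1\text{ for all }s\}.$$

**Lemma 1.2.** *Let $F_j$ be balls exhausting the tree. Let $f_j\in\mathcal E_\rho(X_{F_j})$ satisfy $\|f_j\|_{\mathbb H_s}\le C$ for all $s\in F_j$. Then a subsequence converges on every affinoid to a bounded form. In particular, $M_\rho$ is compact.*

*Proof.* The $f_j$ are eventually uniformly bounded on each $X_F$. Restriction from a ball to a strictly smaller concentric ball is a compact operator, and $E$ is locally compact. Extract a diagonal subsequence. ∎

Define $B(\rho)=\mathrm{Hom}^{\rm cont}_{\mathcal O_E}(M_\rho,E)$. By [ST02], its dual is $M_\rho[1/p]$. It is admissible if and only if $M_\rho$ is finitely generated over the Iwasawa algebra of a compact open subgroup.

**Lemma 1.3.** *$B(\rho)$ is the universal unitary completion of $\omega[\rho]'$.*

*Proof.* The map $\omega[\rho]'\to B(\rho)$ has dense image, because its transpose is injective. Let $\omega[\rho]'\to\Pi$ be a continuous $G$-map to a unitary Banach representation. Its transpose sends the unit ball of $\Pi'$ to a bounded $G$-stable subset of $\omega[\rho]$, hence into a multiple of $M_\rho$. So the map extends to $B(\rho)$. ∎

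## 2. Sections mod $p$ and proof of Theorem 1

The coefficient field in this section is $\bar{\mathbb F}$.

### 2.1. Structure of $\pi(\mathcal L)$

The curve $\bar{\mathbb H}$ is a tree of projective lines $\mathbb P_s$, meeting at their $\mathbb F$-points. To give an equivariant line bundle is to give $G_i$-equivariant line bundles $\mathcal L_i$ on $\mathbb P_{s_i}$ with the same character of $J$ at the node $a_0$. The two degrees and this character determine the bundle.

Let $\mathcal L$ be positive of weight $-1$. Put $W_s=H^0(\mathbb P_s,\mathcal L)^\vee$, and let $W_a$ be the dual of the fibre at the node $a$. Then $W_{s_i}$ has dimension $k_i+1\le q$ and is spanned by the $q+1$ lines $W_a$ with $a\ni s_i$. Dualising the gluing condition gives
$$\pi(\mathcal L)=\operatorname{coker}\Big(\bigoplus_aW_a\to\bigoplus_sW_s\Big).\tag{2}$$
So a $[G]_2$-map out of $\pi(\mathcal L)$ is a $J$-map out of $W_{a_0}$ which extends to a $G_i$-map on $W_{s_i}$ for both $i$.

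Choose a root $s$, and let $\mathrm{Fil}_r$ be the sum of the $W_t$ with $d(s,t)\le r$. Since the graph is a tree, (2) gives
$$\mathrm{Fil}_0=W_s,\qquad \mathrm{Fil}_r/\mathrm{Fil}_{r-1}=\bigoplus_{d(s,t)=r}W_t/W_{a(t)},\tag{3}$$
where $a(t)$ is the edge at $t$ pointing to the root. This is the usual filtration by support, as in [BL94, Bre03].

*Proof of Theorem 1(2).* Let $\phi:\pi(\mathcal L)\to\pi(\mathcal L')$ be nonzero, and let $x$ span $\phi(W_{a_0})$. Denote the spaces attached to $\mathcal L'$ by $W'_s,W'_a$. Write $\pi(\mathcal L')=W'_{a_0}\oplus\bigoplus_tZ_t$, where $Z_t\subset W'_t$ is a complement to the line of the edge pointing to the midpoint of $a_0$.

Suppose $x\notin W'_{a_0}$. Among the $t$ where $x$ has a nonzero component, choose one farthest from that midpoint. Take as root the endpoint $s_i$ of $a_0$ farther from $t$, and put $r=d(s_i,t)\ge1$. Then $x\in\mathrm{Fil}_r$, and its image in (3) is nonzero and supported on the branch through $a_0$. Its $G_i$-translates thus span a space of dimension at least $q+1$. They lie in $\phi(W_{s_i})$, a contradiction.

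Hence $\phi(W_{a_0})=W'_{a_0}$ and $\phi(W_{s_i})=W'_{s_i}$. It follows that $k_i\ge k_i'$, with equality because the sums agree. So $\mathcal L\cong\mathcal L'$, and $\phi$ is unique up to a scalar. ∎

### 2.2. Irreducible quotients

By [BL94], an irreducible smooth representation of $G$ with a central character is a character, a principal series, a twist of the Steinberg representation, or supersingular.

**Proposition 2.1.** *There is no nonzero $[G]_2$-map from $\pi(\mathcal L)$ to a representation of the first three kinds.*

*Proof.* We first show that a section $f\in H^0(\bar{\mathbb H},\mathcal L)$ fixed by all $u(b)$ is zero. Let $\infty_s\in\mathbb P_s$ be the node pointing to the end $\infty$. The $u(b)$ fixing $s$ act on $\mathbb P_s\setminus\{\infty_s\}$ by the translations by $\mathbb F$. The degree is less than $q$, so if $f|_{\mathbb P_s}\neq0$ its divisor is supported at $\infty_s$.

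Thus $f(\infty_s)=0$ whenever the degree at $s$ is positive. Also, $f|_{\mathbb P_s}=0$ as soon as $f$ vanishes at a node other than $\infty_s$. Now move two steps from any vertex $s$, away from $\infty$. One of the two new vertices has positive degree, and the two remarks give $f|_{\mathbb P_s}=0$.

So $\pi(\mathcal L)$ has no nonzero linear form invariant under all $u(b)$. Since $G=P[G]_2$, this excludes characters and principal series.

In the Steinberg representation, the $I_1$-invariants form a line. This line generates a $q$-dimensional representation under each $G_i$. A nonzero map would force $k_0=k_1=q-1$, which is impossible. ∎

**Proposition 2.2.** *Every irreducible admissible supersingular representation $\pi$ of $G$ receives a nonzero $[G]_2$-map from some $\pi(\mathcal L)$.*

*Proof.* Each irreducible smooth representation of $G_1$ is a twist of the simple algebraic module $F(k)\subset\mathrm{Sym}^k$, for a unique $0\le k\le q-1$. We call $k$ its *degree*. All constituents of $\mathrm{Sym}^k/F(k)$ have degree less than $k$.

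Let $\sigma\subset\pi|_{G_1}$ be irreducible of smallest degree $k$. The Hecke operator $T$ is nilpotent on $\mathrm{Hom}_{G_1}(\sigma,\pi)$. So we may choose a nonzero $\phi:\operatorname{c-ind}_{G_1}^G\sigma\to\pi$ with $\phi\circ T=0$.

Choose $\mathcal L_1$ of degree $k$ with $\sigma^\vee\subset H^0(\mathcal L_1)$. The surjection $W_{s_1}\to\sigma$ sends $W_{a_0}$ onto $\sigma^{I_1}$. Let $\xi$ be the character of $J$ on the fibre of $\mathcal L_1$. The character $\xi\xi^w$ extends to a character $\psi$ of $[G]_2$. Comparing highest weights gives $\sigma^\vee\otimes\psi^{-1}\cong\sigma$.

Write $S$ for the divisor of nodes on a component, and put
$$\mathcal L_0=w^*\big(\mathcal L_1^{-1}\otimes\Omega^1(S)\big)\otimes\psi .$$
It has degree $q-1-k$. The residue trivialises the fibre of $\Omega^1(S)$ at $a_0$, so $J$ acts on the fibre of $\mathcal L_0$ by $\xi$. Thus $\mathcal L_0$ and $\mathcal L_1$ glue to a positive bundle $\mathcal L$ of weight $-1$.

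Dualise the sequence $0\to H^0(\mathcal L_0)\to\mathcal L_0|_S\to H^1(\mathcal L_0(-S))\to0$. By Serre duality we obtain
$$0\to R\to\mathrm{ind}_J^{G_0}W_{a_0}\to W_{s_0}\to0,\qquad R=H^0(\mathcal L_1)^w\otimes\psi^{-1}.$$
The module $R$ contains $\sigma^w$, and the constituents of $R/\sigma^w$ have degree less than $k$.

Consider the injection $\iota:\mathrm{ind}_J^{G_0}W_{a_0}\to\operatorname{c-ind}_{G_1}^G\sigma$ induced by $W_{a_0}\to\sigma$. Its image is supported on the neighbours of $s_0$. So $\iota|_{\sigma^w}$ corresponds to a Hecke operator supported at distance one, which is a multiple of $T$ [BL94]. Hence $\phi\iota$ kills $\sigma^w$.

If $\phi\iota(R)$ were nonzero, it would contain an irreducible $G_0$-representation of degree less than $k$. Translating by $w$ would contradict minimality. Therefore $\phi\iota$ factors through $W_{s_0}$, and (2) gives the required map. ∎

*Proof of Theorem 1(1) and (3).* An irreducible admissible representation $\tau$ of $[G]_2$ is a summand of an irreducible admissible representation $\pi$ of $G$. The summands of $\pi|_{[G]_2}$ are isomorphic to $\tau$ or $\tau^w$. By definition, $\tau$ is supersingular when $\pi$ is. Since $w$ permutes our bundles, the two propositions give (1).

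Let $K=\mathbb Q_p$. Every $\mathcal L$ arises from the construction above with $\sigma=W_{s_1}$, and then $R=\sigma^w$. By (2), $\mathrm{ind}_{[G]_2}^G\pi(\mathcal L)\cong\operatorname{c-ind}\sigma/T$, as in [Jun23] (compare [AB15]). This is irreducible and admissible by [Bre03].

Let $K\ne\mathbb Q_p$. By (2), $\mathrm{ind}_{[G]_2}^G\pi(\mathcal L)$ is finitely presented. If it had finite length, an irreducible quotient would be finitely presented too. That quotient is supersingular by Proposition 2.1. But for $K\neq\mathbb Q_p$, no irreducible supersingular representation with a central character is finitely presented ([Sch15] for quadratic $K$, [Wu21] in general). ∎

## 3. Bounded forms of weight one

We now prove Theorem 2(1) and (2). We drop $\rho$ from the notation $\mathcal V_\rho,\mathcal E_\rho,M_\rho$ when it is fixed.

### 3.1. Uniqueness at the boundary

A *disc* is a set $\mathbb D=\{|z-x|\le|\varpi|^m\}$ with $x\in K$ and $m\in\mathbb Z$. A section of $\mathcal V$ on $\mathbb D\cap\mathbb H$ is *negligible* if $|f|y^{1/2}\to0$ uniformly as $y\to0$.

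**Lemma 3.1.** *The space $\mathcal O(\mathbb D)$ is closed in $\mathcal O(\mathbb D\cap\mathbb H)$. It contains every $h$ such that $|h|y\to0$ uniformly as $y\to0$.*

*Proof.* The supremum norm of $\mathcal O(\mathbb D)$ is computed on an affinoid of $\mathbb D\cap\mathbb H$. This gives the first claim.

On $Y_m=\{z\in\mathbb D:y\ge|\varpi|^m\}$, write the Mittag-Leffler decomposition $h=h_m+\sum_xh_{m,x}$. Here $h_m\in\mathcal O(\mathbb D)$, and $x\in K$ runs through centres of the holes. We have
$$|h_{m,x}(z)|\le|\varpi|^m\sup\nolimits_{Y_m}|h|\,/\,|z-x|.$$
The numerator tends to $0$, so $h_m\to h$ on every affinoid. ∎

If $\dim\rho=1$, then $\mathcal V\cong\mathcal O$ isometrically. By the lemma, a bounded form is an entire function. Its norm on the disc of radius $r$ is $O(r^{-1/2})$, so it vanishes. This proves the first assertion of Theorem 2. **From now on $\dim\rho>1$.**

**Proposition 3.2.** *Every negligible section is zero.*

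*Proof.* Let $\mathcal V_{\mathbb D}$ be the subbundle on $\mathbb D\cap\mathbb H$ spanned generically by the negligible sections. Its rank does not depend on $\mathbb D$, because $P$ is transitive on discs. Negligible sections restrict to negligible sections, so the $\mathcal V_{\mathbb D}$ glue to a $P$-stable subbundle. Suppose it is nonzero. By Lemma 1.1 it equals $\mathcal V$.

Choose negligible sections $g_1,\dots,g_r$ on some $\mathbb D\cap\mathbb H$ which are generically a basis. By Lemma 3.1, the pairing of two negligible sections lies in $\mathcal O(\mathbb D)$. The function $\det\langle g_i,g_j\rangle$ is nonzero, so after shrinking $\mathbb D$ it is a unit. Then the $g_i$ are a basis of $\mathcal V$ on $\mathbb D\cap\mathbb H$, and every negligible section lies in $\bigoplus_j\mathcal O(\mathbb D)g_j$.

This applies to $u(b)g_i$ for small $b$. Differentiating in $b$ and using closedness gives $dg_i/dz\in\bigoplus_j\mathcal O(\mathbb D)g_j$. So the connection extends to $\mathbb D$.

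By Cauchy's theorem it has a basis of horizontal sections on a smaller disc. By transitivity of $P$, the bundle $\mathcal V$ has such a basis on every $\mathbb D\cap\mathbb H$. These connected sets exhaust $\mathbb H$, so $\mathcal V$ has a global horizontal basis. This contradicts Lemma 1.1(2). ∎

Call a sequence $\gamma_j=\left(\begin{smallmatrix}\varpi^{m_j}&x_j\\0&1\end{smallmatrix}\right)$ *contracting* if $x_j\in\mathcal O_K$ and $m_j\to+\infty$.

**Corollary 3.3.** *Let $f\in\omega[\rho]$. If $\gamma_j^{-1}f\to0$ for every contracting sequence, then $f=0$.*

*Proof.* Let $z_j$ be points of the unit disc with $y(z_j)\to0$. We can write $z_j=\gamma_jz_j'$ with $(\gamma_j)$ contracting and $z_j'$ in the affinoid $\{|z|\le1,\ y\ge|\varpi|\}$. So $f$ is negligible on the unit disc. ∎

### 3.2. The residue complex

For $a\ni s$, let $\mathrm{res}_{s,a}$ be the residue on $C_a$, taken in the hole of $X_s$ that $C_a$ bounds. If $a=\{s,s'\}$, then $\mathrm{res}_{s',a}=-\mathrm{res}_{s,a}$. For a family $g=(g_a)$ with $g_a\in\mathcal E(C_a)$, define $(\delta g)_s\in\mathcal E(X_s)'$ by
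$$(\delta g)_s(f)=\sum_{a\ni s}\mathrm{res}_{s,a}\langle g_a,f\rangle\,dz .$$
Families carry the supremum norm. The map $\delta$ is $\mathrm{SL}_2(K)$-equivariant and has norm at most $1$.

**Lemma 3.4.**

1. *There is a constant $C$ such that, for all $g$ and $s$, some $f_s\in\mathcal E(X_s)$ satisfies $\|f_s-g_a\|_{C_a}\le C\|(\delta g)_s\|$ for every $a\ni s$.*
2. *Let $F$ be a ball and let $\mu_s\in\mathcal E(\mathbb H_s)'$ for $s\in F$. If $\sum_s\mu_s$ vanishes on $\mathcal E(X_F)$, then $\mu=\delta g$ for a finitely supported $g$.*

*Proof.* The ring $\mathcal O(X_F)$ is principal, so $\mathcal V$ is free on $X_F$. Using dual bases we may assume $\mathcal V=\mathcal O$. The constant in (1) will be uniform, because $\mathrm{SL}_2(K)$ has two orbits of vertices.

(1) Expand $g_a$ in powers of $z-x_a$, where $x_a\in K$ is a centre of $C_a$. Its principal part consists of the negative powers, except at the hole containing $\infty$, where it consists of the nonnegative powers. Let $f_s$ be the sum of the principal parts.

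By the residue theorem, subtracting $f_s$ does not change $(\delta g)_s$. Each $g_a-f_s$ has zero principal part. Its Laurent coefficients are then, up to sign, the values of $(\delta g)_s$ on the monomials $(z-x_a)^{-j-1}$ for $j\ge0$, or $(z-x_a)^j$ at the hole containing $\infty$. These monomials attain their supremum over $X_s$ on $C_a$, which gives the bound.

(2) Put $g(t)=\sum_{s\in F}\mu_s\big(z\mapsto(z-t)^{-1}\big)$. It is analytic on the open annuli and discs forming the complement of $\bigcup_{s\in F}\mathbb H_s$. It vanishes outside $X_F$, hence on all of those discs. So its restrictions to the circles $C_a$ are almost all zero.

For $f\in\mathcal O(X_s)$, Cauchy's formula shows that $\sum_{a\ni s}\mathrm{res}_{s,a}\,f(t)(z-t)^{-1}dt$ equals $f(z)$ on $\mathbb H_s$ and $0$ on the other $\mathbb H_{s'}$. Therefore $\delta g=\mu$. ∎

**Proposition 3.5.** *There is a constant $C$ with $\|g\|\le C\|\delta g\|$ for all finitely supported $g$.*

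*Proof.* Otherwise there are $g^j$ with $|\varpi_E|\le\|g^j\|\le1$ and $\|\delta g^j\|\to0$. After translating, we may assume that $\|g^j\|$ is attained at $a_0$.

Lemma 3.4(1) gives uniformly bounded families $(f_s^j)_s$, each finitely supported, with $f_s^j-g_a^j\to0$ uniformly on the circles. By Tate acyclicity and the open mapping theorem, on each $X_F$ these families differ from true sections by errors tending to $0$. By Lemma 1.2, we may assume that they converge to a nonzero $f\in\omega[\rho]$.

The translates of $f$ span $\mathcal V$ generically, by Lemma 1.1(1). So $\langle f,\gamma f\rangle\ne0$ for some $\gamma\in G$. Consider the differential forms
$$\eta^j_s=\langle f^j_s,\gamma f^j_{\gamma^{-1}s}\rangle\,dz ,$$
with the norm $\|h\,dz\|=\sup|h|y$. Their jumps across the circles tend to $0$ uniformly, while $\max_s\|\eta_s^j\|$ does not. Fix a large $j$ and rescale, so that this maximum is $1$ and all jumps have norm less than $1$.

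Take the semistable model over $\mathcal O_E$ with one component for each vertex and each midpoint of an edge. The $X_s$ and $C_a$ come from open formal subschemes of this model. The forms of norm at most $1$ are the sections of $\Omega^1(\log)$. Thus the $\eta_s^j$ glue to a nonzero logarithmic form on the special fibre, supported on finitely many components.

On an outermost component of its support, this is a nonzero form on $\mathbb P^1$ with at most one pole, and that pole is simple. No such form exists. ∎

### 3.3. Density and full faithfulness

*Proof of Theorem 2(1).* Let $\ell\in\omega[\rho]'$ vanish on $M$. We must show that $\ell=0$. By the maximum principle and Hahn–Banach, $\ell=\sum_s\lambda_s$ for a finitely supported family $\lambda_s\in\mathcal E(\mathbb H_s)'$.

For each $\epsilon>0$ there is a ball $F$ containing the support of $\lambda$ such that
$$\Big|\sum\nolimits_s\lambda_s(f)\Big|\le\epsilon\max_{s\in F}\|f\|_{\mathbb H_s}\quad\text{for all }f\in\mathcal E(X_F).$$
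Otherwise Lemma 1.2 would produce a bounded form not killed by $\ell$.

By Hahn–Banach there are $\nu_s\in\mathcal E(\mathbb H_s)'$, for $s\in F$, of norm at most $\epsilon$ and with $\sum_s(\lambda_s-\nu_s)=0$ on $\mathcal E(X_F)$. Lemma 3.4(2) gives a finitely supported $g^\epsilon$ with $\|\delta g^\epsilon-\lambda\|\le\epsilon$. By Proposition 3.5, the $g^\epsilon$ converge as $\epsilon\to0$. Their limit $g$ satisfies $\delta g=\lambda$, and $\|g_a\|\to0$ at infinity in the tree.

By Lemma 3.4(1), on every half-tree missing the support of $\lambda$, the $g_a$ come from a single section of $\mathcal E$. After translation by $G$ this section is negligible, so it vanishes by Proposition 3.2. Hence $g$ is finitely supported. For $f\in\omega[\rho]$, the residues in $\ell(f)=\sum_s(\delta g)_s(f)$ now cancel in pairs. ∎

*Proof of Theorem 2(2).* By duality, we must determine the continuous $G$-maps $T:M_{\rho'}\to M_\rho$ after inverting $p$. We claim that $f(z_0)=0$ implies $(Tf)(z_0)=0$.

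Enlarge $E$ so that $z_0$ is an $E$-point. The form $h=f/(z-z_0)$ is bounded. For a contracting sequence $(\gamma_j)$, put
$$d_j=\gamma_j^{-1}f-(x_j-z_0)\gamma_j^{-1}h=\varpi^{m_j}z\,\gamma_j^{-1}h .$$
The first expression shows that $d_j$ stays in a fixed multiple of $M_{\rho'}$. The second shows that $d_j\to0$. Hence
$$\gamma_j^{-1}\big(Tf-(z-z_0)Th\big)=Td_j-\varpi^{m_j}z\,\gamma_j^{-1}Th\longrightarrow0 .$$
Corollary 3.3 gives $Tf=(z-z_0)Th$, which proves the claim.

By density, $\mathcal E_{\rho'}$ has local bases $f_1,\dots,f_r$ consisting of bounded forms. If $f=\sum c_if_i$ locally, apply the claim at each $z_0$ to $f-\sum c_i(z_0)f_i$. This gives $Tf=\sum c_iTf_i$. So $T$ comes from a unique bundle map, which is $G$-equivariant. We conclude by Lemma 1.1(1). ∎

## 4. Admissibility

### 4.1. The case $K\ne\mathbb Q_p$

For an oriented edge $e$, let $\bar e$ be its opposite and $\mathcal T_e$ the set of vertices on the side to which $e$ points. For $n\ge0$ put
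$$N_{e,n}=\{f\in M:\ \|f\|_{\mathbb H_s}\le|\varpi_E|^n\text{ for all }s\in \mathcal T_e\}.$$
Clearly $N_{e,n}\cap N_{\bar e,n}=\varpi_E^nM$.

**Lemma 4.1.** *$N_{e,n}+N_{\bar e,n}$ has finite index in $M$.*

*Proof.* For $f\in M$, let $f^\natural$ be the family equal to $f$ on $\mathbb H_s$ for $s\in \mathcal T_e$, and to $0$ for the other $s$.

Let $\mu=(\mu_s)_{s\in F}$ annihilate $\mathcal E(X_F)$. By Lemma 3.4(2) and Proposition 3.5, $\mu=\delta g$ with $\|g\|\le C\|\mu\|$. All residues in $\mu(f^\natural)$ cancel except the one on $C_e$. So $|\mu(f^\natural)|\le C\|\mu\|\,\|f\|_{C_e}$.

By Hahn–Banach, the distance from $f^\natural$ to $\mathcal E(X_F)$ in $\prod_{s\in F}\mathcal E(\mathbb H_s)$ is at most $C\|f\|_{C_e}$, for every $F$. Suppose this bound is less than $|\varpi_E|^n$. Lemma 1.2 then gives $f^+\in N_{\bar e,n}$ with $f-f^+\in N_{e,n}$. So the sum is open in the compact module $M$. ∎

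We now prove the "only if" part of Theorem 2(3). Let $U_j\subset\mathrm{SL}_2(\mathcal O_K)$ be the congruence subgroup of level $p^{j+2}$. The ring $\Lambda=\mathcal O_E[[U_0]]$ is Auslander regular, of some dimension $d$. For a finitely generated module $X$, put $\mathrm E_i(X)=\mathrm{Ext}_\Lambda^{d-i}(X,\Lambda)$. We use the following standard facts [Ven02].

- $\mathrm E_i(X)$ has dimension at most $i$. It vanishes if $X$ is finite and $i\ne0$.
- $\mathrm E_0(X)$ has the same length as the largest finite submodule of $X$.
- The functors $\mathrm E_i$ commute with restriction to open subgroups.

A finitely generated $k_E[[U_j]]$-module $X$ of dimension at most $1$ has a Hilbert–Samuel multiplicity $m_j(X)\in\mathbb N$. It is additive, and it vanishes exactly on finite modules. For a $k_E[[U_0]]$-module we have $m_j(X)=p^jm_0(X)$. Indeed, $\mathrm{gr}\,k_E[[U_0]]$ is a polynomial ring, and $\mathrm{gr}\,k_E[[U_j]]$ is the subring generated by the $p^j$-th powers of the variables.

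Suppose that $K\ne\mathbb Q_p$ and that $B(\rho)$ is admissible. The centre acts by a character, so $M$ is finitely generated over $\Lambda$. Put $\bar M=M/\varpi_EM$ and $\bar M_e=M/N_{e,1}$.

*Step 1: $\mathrm E_1(\bar M_e)$ is finite.* (Compare [Tim23] on modules of dimension one.) Let $e_1,\dots,e_r$ be fixed by $U_j$, with the $\mathcal T_{e_i}$ pairwise disjoint. By Lemma 4.1, the composite
$$\bigoplus_iN_{\bar e_i,1}/\varpi_EM\to\bar M\to\bigoplus_i\bar M_{e_i}$$
is injective with finite cokernel. Hence $\bigoplus_i\mathrm E_1(\bar M_{e_i})$ embeds in $\mathrm E_1(\bar M)$.

The group $U_j$ fixes the ball of radius $(j+2)v(p)$ around $s_1$. So we can take $r\ge p^{j[K:\mathbb Q_p]}$. All oriented edges are conjugate under $G$. If $\mathrm E_1(\bar M_e)$ were infinite, we would get
$$p^{j[K:\mathbb Q_p]}\le m_j(\mathrm E_1(\bar M))=p^j\,m_0(\mathrm E_1(\bar M))$$
for every $j$. This is impossible.

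Now orient $a_0$ towards $s_1$ and call it $e$. Let $N_n\subset M$ be the preimage of the largest finite submodule of $M/N_{e,n}$. The $N_n$ decrease. Let $\bar N_n$ be their images in $\bar M$.

*Step 2: the length $t_n$ of $\bar N_1/\bar N_n$ is finite and tends to infinity.* We have
$$N_{e,1}\cap(N_{e,n}+N_{\bar e,n})\subset N_{e,n}+\varpi_EM,$$
so $t_n$ is finite by Lemma 4.1. The module $\bar M$ is infinite by Theorem 2(1). Since $w$ exchanges $N_{e,1}$ and $N_{\bar e,1}$, Lemma 4.1 shows that $\bar N_1$ is infinite too. By compactness, it remains to prove $\bigcap_nN_n=0$.

Let $f$ lie in this intersection. Then $\sup_{s\in \mathcal T_e}\|u(b)f-f\|_{\mathbb H_s}\to0$ as $b\to0$. For a contracting sequence we have $\gamma_js_1\in \mathcal T_e$ eventually, and $u(b)\gamma_j^{-1}=\gamma_j^{-1}u(\varpi^{m_j}b)$. So every limit point of $\gamma_j^{-1}f$ in $M$ is fixed by all $u(b)$. It is then horizontal, hence zero. Corollary 3.3 gives $f=0$.

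*Step 3: the contradiction.* Put $Q_n=M/N_n$. It has no nonzero finite submodule, and $Q_0=0$. Multiplication by $\varpi_E$ embeds $M/N_{e,n-1}$ in $M/N_{e,n}$. It therefore gives an exact sequence
$$0\to Q_{n-1}\to Q_n\to Y_n\to0,\qquad Y_n=\bar M/\bar N_n .$$

The module $Y_n$ is an extension of $Q_1$ by $\bar N_1/\bar N_n$. Thus $\mathrm E_0(Y_n)$ has length $t_n$. Also $\mathrm E_1(Y_n)\cong\mathrm E_1(Q_1)\cong\mathrm E_1(\bar M_e)$ has a finite length $c$ independent of $n$. The exact sequence
$$\mathrm E_1(Y_n)\to\mathrm E_1(Q_n)\to\mathrm E_1(Q_{n-1})\to\mathrm E_0(Y_n)\to\mathrm E_0(Q_n)=0$$
gives by induction
$$0\le\operatorname{length}\mathrm E_1(Q_n)\le\sum_{i=1}^n(c-t_i).$$
This contradicts Step 2. ∎

### 4.2. Admissible completions

Fix a discrete, torsion-free, cocompact subgroup $\Gamma\subset\mathrm{SL}_2(K)$. It is free of finite rank. Let $R$ be the $\varpi_E$-adic completion of $\mathcal O_E[\Gamma]$, and put $\bar R=k_E[\Gamma]$. An *integral representation* is a homomorphism $\sigma:\Gamma\to\mathrm{GL}_N(\mathcal O_{E'})$ with $E'/E$ finite.

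An $n\times n$ matrix is *full* if it is not a product of an $n\times r$ and an $r\times n$ matrix with $r<n$. We use the following facts about $\bar R$.

- Finitely generated projective modules are free.
- $\bar R$ embeds in the free skew field, where every full matrix becomes invertible ([Coh06, Chapter 7], [Lew74]).
- Consequently, a full matrix is invertible in some finite-dimensional representation of $\Gamma$ over $\bar k_E$ [Ami66].

**Lemma 4.2.** *Let $A$ be a square matrix over $R$ with $\det\sigma(A)\ne0$ for every integral representation $\sigma$. Then $A$ is invertible over $R[1/p]$.*

*Proof.* We first make the reduction $\bar A$ full, in the manner of Langton [Lan75]. If it is not full, write $A=A_1A_2+\varpi_EA_3$, with $A_1$ of size $n\times r$ and $r<n$. Replace $A$ by
$$\begin{pmatrix}A_3&A_1\\-A_2&\varpi_E1_r\end{pmatrix}.$$
The Schur complement is $\varpi_E^{-1}A$, so neither the hypothesis nor the conclusion changes. The valuation of the determinant in the trivial representation drops by $n-r$. The process therefore stops, and we may assume $\bar A$ full. If $\bar A$ is invertible, so is $A$.

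Suppose it is not. Then the left module with generators $x_j$ and relations $\sum_j\bar A_{ij}x_j=0$ is nonzero. We use the linear form of M. Hall's argument [Hal49]. Let $Z$ be the span of the $\gamma x_j$, for words $\gamma$ no longer than the longest one occurring in $\bar A$. For each free generator $\gamma$, extend $\gamma:Z\cap\gamma^{-1}Z\to\gamma Z\cap Z$ to an automorphism of $Z$. This defines a finite-dimensional representation in which $(x_j)$ is a nonzero kernel vector of $\bar A$.

Since $\bar A$ is full, it is invertible in another finite-dimensional representation. Taking direct sums, we may give both the same dimension $N$. View $\det\sigma(A)$ as a function on the formal completion of $\mathrm{Hom}(\Gamma,\mathrm{GL}_N)$, whose special fibre is integral. The reduction of this function is nonzero and has a zero. Its zero locus is thus nonempty and flat over $\mathcal O_E$, so it has an $\mathcal O_{E'}$-point. This contradicts the hypothesis. ∎

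*Proof of Theorem 2(4).* Let $\mathfrak X=\Gamma\backslash\hat{\mathbb H}$, over $\mathcal O_E$. Let $\mathcal F$ be an $\mathcal O_E$-flat coherent model of the descent of $\mathcal E$. Choose a finite affine cover of $\mathfrak X$ which trivialises the covering $\hat{\mathbb H}\to\mathfrak X$. Let $C^\bullet$ be the alternating Čech complex of $\mathcal F$ twisted by the local system $R$. Its terms are completed free right $R$-modules, and $C^\bullet\hat\otimes_RN$ is the Čech complex of the twist by $N$.

The reduction of $\mathcal F$ is a successive extension of sheaves on single components, and the covering is trivial on each component. So $C^\bullet/\varpi_E$ is perfect over $\bar R$. Its Tor-amplitude lies in $[0,1]$, because $\mathfrak X$ is a curve. Lifting, we obtain a two-term complex $[R^b\xrightarrow{A}R^a]$ which computes $C^\bullet\hat\otimes_RN$ for every complete $\mathcal O_E$-flat $R$-module $N$.

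By Lemma 1.1(3), $\mathcal E\cong\mathcal E^\vee\otimes\Omega^1$ on $\Gamma\backslash\mathbb H$. Its Euler characteristic is zero by Serre duality, so $a=b$.

Take $N=\mathrm{Map}(\Gamma,\mathcal O_E)$ and a bounded form $f\ne0$. The family $(\gamma f)_{\gamma\in\Gamma}$ is relatively compact on each affinoid. It therefore defines a nonzero element of $H^0(C^\bullet\hat\otimes_RN)[1/p]$. So $A$ is not invertible over $R[1/p]$.

By Lemma 4.2, $(\omega[\rho]\otimes\sigma)^\Gamma\ne0$ for some integral $\sigma$. These sections are bounded, since $\Gamma$ is cocompact. Their coordinates span a nonzero finite-dimensional $\Gamma$-stable subspace $S\subset M[1/p]$. The rule $b\mapsto(g\mapsto (gb)|_S)$ defines a nonzero continuous $G$-map from $B(\rho)$ to the continuous induction $\mathrm{Ind}_{\Gamma\varpi^{\mathbb Z}}^GS'$. This induction is unitary. It is admissible because $\Gamma\varpi^{\mathbb Z}$ is discrete and cocompact in $G$. ∎

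## 5. The case $K=\mathbb Q_p$

### 5.1. Proof of Theorem 3

Normalise class field theory so that the cyclotomic character is $\varepsilon(x)=x|x|$. The representation $\Pi(V)$ of [Col10, CDP14] has central character $\varepsilon^{-1}\det V$. It is admissible and irreducible when $V$ is absolutely irreducible.

We take the unitary normalisation of the Langlands parameter of $\rho$, using the same $p^{1/2}$ as in (1). Its determinant is the central character of $\rho$, which has finite order. The parameter is irreducible, so it has finite image and extends to a Galois representation $V_\rho$. By Sen's theorem, a representation is Hodge–Tate of weights $(0,0)$ if and only if inertia acts through a finite quotient. With the classical correspondence, this gives the second assertion of Theorem 3.

For a character $\eta$, write $\Pi(D_{\rm rig}(V)\otimes\eta)=\Pi(V)^{\rm an}\otimes\eta\circ\det$. Put $\Delta=D_{\rm rig}(V_\rho)\otimes|\cdot|^{1/2}$. This $(\varphi,\Gamma)$-module is de Rham of weights $(0,0)$ and is not trianguline. Let $\Delta_1\subset\Delta$ be a submodule of weights $(0,1)$. It is irreducible of degree zero, hence étale.

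By compatibility of the $p$-adic and classical correspondences, the smooth vectors $\Pi(\Delta_1)^{\rm sm}$ form the Jacquet–Langlands transfer of $\rho$ (see [CDN20, §0.2]). Put $Q=(\Pi(\Delta_1)/\Pi(\Delta_1)^{\rm sm})'$. We quote three results.

**(a)** Colmez's change of weight ([Col19, Théorèmes 0.6 and 0.8]; see also [Din23, Theorem 1.1 and Remark 1.2]). The space $Q$ carries an operator $\partial$. Replacing the action of $g$ by $(a-c\partial)^{-1}g$ gives $\Pi(\Delta)'$, up to a twist by an integer power of $\det$.

**(b)** The theorem of Dospinescu–Le Bras ([DLB17, Théorèmes 1.2 and 1.7, Remarque 1.3]; for general central characters see also [CDN20, Proposition 0.9] and [Van24, §11.3]). There is a topological $G$-isomorphism $Q\cong H^0(\mathbb H,\mathcal V_\rho)$, under which $\partial$ is multiplication by $z$.

**(c)** The theorem of Colmez–Dospinescu [CD14]. The universal unitary completion of $\Pi(V)^{\rm an}$ is $\Pi(V)$.

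Combine (a) and (b), as in [Col19, Remarque 0.11]. Then $\Pi(\Delta)'$ is $H^0(\mathbb H,\mathcal V_\rho)$ with the action $\det(g)^m(a-cz)^{-1}g$, for some $m\in\mathbb Z$. A scalar $x$ acts on $\Pi(\Delta)'$ by $x$ times a smooth character. Hence $2m-1=1$, that is, $m=1$. Comparing with (1), we find
$$(\Pi(V_\rho)^{\rm an})'=\Pi(\Delta)'\otimes|\det|^{1/2}\cong\omega[\rho].$$
Lemma 1.3 and (c) give $B(\rho)\cong\Pi(V_\rho)$. This also completes Theorem 2(3). ∎

### 5.2. Proof of Corollary 4

Let $\theta$ be a fundamental character of $\mathbb F_{p^2}^\times$. By [Jun23, Théorème 1, Lemme 3 and Corollaire 4], the positive bundles of weight $-1$ are the twists, by unitary characters, of bundles $\mathcal L^{(t)}$ with $1\le t\le p$. The bundle $\mathcal L^{(t)}$ has degrees $(t-1,p-t)$. Up to a character, its generic fibre is $\mathcal O(-1)$ tensored with the $\theta^{\pm t}$-part of the first covering, for a fixed sign.

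These bundles descend to $\mathcal O_E$. Indeed, the covering descends, and a model is determined by its valuations along the components. We take the twisting characters with values in $\mathcal O_E^\times$, allowing $E$ to vary.

Let $\rho_t$ be induced from the character $\theta^{\pm t}$ of $\mathcal O_D^\times p^{\mathbb Z}$. It is irreducible because $p+1\nmid t$. If $\mathcal L$ is a twist of $\mathcal L^{(t)}$, the generic fibre of $\mathcal L\oplus w^*\mathcal L$ is a unitary twist of $\mathcal E_{\rho_t}$. The two invariant metrics are equivalent by cocompactness. Put $B(\mathcal L)=H^0(\hat{\mathbb H},\mathcal L)^\vee[1/p]$. Then $\mathrm{ind}_{[G]_2}^GB(\mathcal L)$ is a unitary twist of $B(\rho_t)\cong\Pi(V_{\rho_t})$.

Up to twist, the $\rho_t$ are all the two-dimensional irreducible representations of level zero. Their parameters are, up to twist, all the tame irreducible ones. This identifies the image of our map.

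Suppose that $\mathcal L$ and $\mathcal L'$ have the same image. The reduction of $B(\mathcal L)$ is $\pi(\mathcal L|_{\bar{\mathbb H}})$ by [Jun23, Proposition 5]. It is irreducible by Theorem 1, so $B(\mathcal L)$ is irreducible. After replacing $\mathcal L'$ by $w^*\mathcal L'$ if necessary, we have $B(\mathcal L)\cong B(\mathcal L')$.

By Theorem 1(2), the two bundles have the same reduction. So $\mathcal L'=\mathcal L\otimes\eta\circ\det$ with $\eta\equiv1\pmod{\varpi_E}$. Comparing central characters gives $\eta^2=1$. Since $p\ne2$, we conclude that $\eta=1$. ∎

## References

- [AB15] U. K. Anandavardhanan, G. Borisagar, *Iwahori–Hecke model for supersingular representations of $\mathrm{GL}_2(\mathbb Q_p)$*, J. Algebra 423 (2015).
- [Ami66] S. A. Amitsur, *Rational identities and applications to algebra and geometry*, J. Algebra 3 (1966).
- [BL94] L. Barthel, R. Livné, *Irreducible modular representations of $\mathrm{GL}_2$ of a local field*, Duke Math. J. 75 (1994).
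- [Bre03] C. Breuil, *Sur quelques représentations modulaires et $p$-adiques de $\mathrm{GL}_2(\mathbb Q_p)$ I*, Compositio Math. 138 (2003).
- [CD14] P. Colmez, G. Dospinescu, *Complétés universels de représentations de $\mathrm{GL}_2(\mathbb Q_p)$*, Algebra Number Theory 8 (2014).
- [CDN20] P. Colmez, G. Dospinescu, W. Nizioł, *Cohomologie $p$-adique de la tour de Drinfeld : le cas de la dimension 1*, J. Amer. Math. Soc. 33 (2020).
- [CDP14] P. Colmez, G. Dospinescu, V. Paškūnas, *The $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$*, Camb. J. Math. 2 (2014).
- [Coh06] P. M. Cohn, *Free ideal rings and localization in general rings*, Cambridge Univ. Press, 2006.
- [Col10] P. Colmez, *Représentations de $\mathrm{GL}_2(\mathbb Q_p)$ et $(\varphi,\Gamma)$-modules*, Astérisque 330 (2010).
- [Col19] P. Colmez, *Correspondance de Langlands locale $p$-adique et changement de poids*, J. Eur. Math. Soc. 21 (2019).
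- [Din23] Y. Ding, *Change of weights for locally analytic representations of $\mathrm{GL}_2(\mathbb Q_p)$*, arXiv:2307.04332.
- [DLB17] G. Dospinescu, A.-C. Le Bras, *Revêtements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique*, Ann. of Math. 186 (2017).
- [GK04] E. Grosse-Klönne, *Integral structures in automorphic line bundles on the $p$-adic upper half plane*, Math. Ann. 329 (2004).
- [Hal49] M. Hall, *Coset representations in free groups*, Trans. Amer. Math. Soc. 67 (1949).
- [Jun23] D. Junger, *Cohomologie mod $p$ des fibrés en droites équivariants sur le demi-plan de Drinfeld*, arXiv:2306.09007.
- [Lan75] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).
- [Lew74] J. Lewin, *Fields of fractions for group algebras of free groups*, Trans. Amer. Math. Soc. 192 (1974).
- [Lin25] G. Linden, *Classification of equivariant line bundles on the Drinfeld upper half plane*, arXiv:2510.10330.
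- [Pan17] L. Pan, *First covering of the Drinfel'd upper half-plane and Banach representations of $\mathrm{GL}_2(\mathbb Q_p)$*, Algebra Number Theory 11 (2017).
- [Sch15] B. Schraen, *Sur la présentation des représentations supersingulières de $\mathrm{GL}_2(F)$*, J. Reine Angew. Math. 704 (2015).
- [ST02] P. Schneider, J. Teitelbaum, *Banach space representations and Iwasawa theory*, Israel J. Math. 127 (2002).
- [Tei93] J. Teitelbaum, *Modular representations of $\mathrm{PGL}_2$ and automorphic forms for Shimura curves*, Invent. Math. 113 (1993).
- [Tim23] J. Timmins, *The canonical dimension of modules for Iwasawa algebras*, preprint, 2023.
- [Van24] A. Vanhaecke, *Cohomologie de systèmes locaux $p$-adiques sur les revêtements du demi-plan de Drinfeld*, arXiv:2405.10048.
- [Ven02] O. Venjakob, *On the structure theory of the Iwasawa algebra of a $p$-adic Lie group*, J. Eur. Math. Soc. 4 (2002).
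- [Wu21] Z. Wu, *A note on presentations of supersingular representations of $\mathrm{GL}_2(F)$*, Manuscripta Math. 165 (2021).
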